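\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title[Multilinear Bochner-Riesz means]{The critical index of multilinear Bochner-Riesz means on $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical index of the $k$-linear Bochner-Riesz means on
$L^2(\rn)\times\cdots\times L^2(\rn)$ is shown to be
$\max\{\frac{k-2}4,\frac{kn}{2(n+1)}-1\}$ for all $k\ge3$ and $n\ge1$.
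Above this index the maximal operator is bounded into $L^{2/k}$. Below it the means are unbounded and may diverge almost everywhere. This closes the gap between $\frac{k-2}4$ and $\frac{k-2}2$ left in \cite{HLZ}. We also obtain the sharp Sobolev threshold for compactly supported radial $k$-linear multipliers, and the sharp order of almost everywhere summability on $L^q$ for a range of $q>2$.
\end{abstract}

\maketitle

\section{Introduction}

The theory of multilinear multipliers, which goes back to Coifman and Meyer \cite{CM}, has no substitute for Plancherel's theorem. Its basic estimate, from $L^2\times\cdots\times L^2$ to $L^{2/k}$, has to be proved separately for each class of symbols; see \cite{GHHP}. The model example of a symbol with a curved singularity is provided by the $k$-linear Bochner-Riesz means
$$
A^\la_t(\vec f\,)(x)=\int_{\bbr^{kn}}(1-t^2|\xi|^2)_+^\la\prod_{i=1}^k\wh f_i(\xi_i)\,e(x\cdot\xi_i)\,d\xi
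$$
and their maximal operator $T_*^\la(\vec f\,)=\sup_{t>0}|A_t^\la(\vec f\,)|$. Here $\la\ge0$, $\vec f=(f_1,\dots,f_k)$, $e(y)=e^{2\pi iy}$, and $\wh f(\xi)=\int_{\rn}f(x)e(-x\cdot\xi)\,dx$.

For $k=2$ these means were studied in \cite{GL,DG} when $\la=0$ and in \cite{BGSY,JLV} when $\la>0$. Grafakos, He and Honz\'ik \cite{GHH} proved that $T_*^\la$ maps $L^2\times L^2$ to $L^1$ for $\la>\frac{2n+3}4$. This was improved by Jeong and Lee \cite{JL}, and Jotsaroop and Shrivastava \cite{JS} reached all $\la>0$. So the critical index on $L^2$ is zero for $k=2$, as it is for $k=1$. The case $k\ge3$ was taken up by Shuin \cite{Shuin} and by He, Li and Zheng \cite{HLZ}. For equal exponents the latter work gives the following.

\smallskip
\noindent{\bf Theorem (\cite[Theorems 1.1--1.3]{HLZ}).}
{\it Let $n\ge2$. The operator $T_*^\la$ is bounded from $L^2\times\cdots\times L^2$ to $L^{2/k}$ if $\la>\frac{k-2}2$, and is unbounded if $\la<\frac{k-2}4$. If $2\le q<\infty$ and
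$$
\la>\max\big\{\tfrac{k-2}2,\ kn(\tfrac12-\tfrac1q)-1\big\},
$$
then $A_t^\la(\vec f\,)\to f_1\cdots f_k$ a.e.\ as $t\to0$, for all $f_i\in L^q(\rn)$.}
\smallskip

We determine the critical index on $L^2$ in all the remaining cases. Throughout the paper $k\ge3$ and $n\ge1$.

\begin{thm}\label{main}
Let
$$
\La=\max\Big\{\frac{k-2}4,\ \frac{kn}{2(n+1)}-1\Big\}.
$$

{\rm(i)} If $\la>\La$, then $T_*^\la$ is bounded from $L^2(\rn)\times\cdots\times L^2(\rn)$ to $L^{2/k}(\rn)$. For all $f_i\in L^2$ we have $A^\la_t(\vec f\,)\to f_1\cdots f_k$ as $t\to0$, almost everywhere and in $L^{2/k}$.

{\rm(ii)} If $0\le\la<\La$, then $A_1^\la$ is unbounded between these spaces, and there are $f_i\in L^2$ such that $\limsup_{t\to0}|A_t^\la(\vec f\,)|=\infty$ almost everywhere.
\end{thm}

Thus the sufficient condition $\la>\frac{k-2}2$ is never optimal, and the necessary condition $\la\ge\frac{k-2}4$ is optimal exactly when $(k-2)(n-1)\le4$. In all other cases the index is governed by
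$$
\kappa=\frac n{2(n+1)},
$$
the critical Sobolev exponent in Carleson's problem for the Schr\"odinger equation. This exponent was identified by Bourgain \cite{Bourgain} and by Du and Zhang \cite{DZ}, and we rely on both works.

Part (i) is a consequence of a result on general radial symbols. For a bounded compactly supported function $m$ on $\bbr$, let $T_m$ be the $k$-linear operator with symbol $m(|\xi|^2)$, $\xi\in\bbr^{kn}$, and set
$$
T_m^*(\vec f\,)=\sup_{t>0}|T_{m(t^2\cdot)}(\vec f\,)|,\qquad
\|m\|_{r,s}=\big\|(1+|\tau|)^sm^\vee(\tau)\big\|_{L^r(\bbr)}.
$$
For $f_i\in L^2$ the integrals defining these operators converge absolutely.

\begin{thm}\label{general}
Let $1\le r\le\infty$ and
$$
s_r=\max\Big\{\Big(k-\frac2r\Big)\kappa,\ \frac{k+2}4-\frac1r\Big\}.
$$
If $s>s_r$, then for all $m$ supported in $[-1,1]$ we have
\begin{equation}\label{gen}
\|T_m(\vec f\,)\|_{L^{2/k}}\le C\|m\|_{r,s}\prod_{i=1}^k\|f_i\|_{L^2}.
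\end{equation}
When $r=\infty$ the same bound holds for $T_m^*$. If $s<s_r$, then \eqref{gen} fails.
\end{thm}

For $r=2$ the quantity $\|m\|_{2,s}$ is the usual Sobolev norm, and the sharp number of derivatives is $\max\{\frac{(k-1)n}{2(n+1)},\frac k4\}$. For radial multipliers in the bilinear case we refer to \cite{BGSY,HM}.

We will use several times the following classical formula \cite[Section 2.8]{Erdelyi}. If $\la\ge0$ and $|y|\ge1$, then, uniformly for $H$ in a bounded subset of $C_c^\infty(\bbr)$,
\begin{equation}\label{erd}
\Big|\int_0^\infty\mu^\la H(\mu)e(y\mu)\,d\mu\Big|
=\frac{\Gamma(\la+1)|H(0)|}{(2\pi|y|)^{\la+1}}+O(|y|^{-\la-2}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main} (i) assuming Theorem~\ref{general}]
Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, and let $m(\mu)=\chi(\mu)(1-\mu)_+^\la$. Then $T_m^*=T_*^\la$, and $\|m\|_{\infty,\la+1}<\infty$ by \eqref{erd}. Since $s_\infty=\La+1$, the maximal estimate follows.

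For Schwartz functions $g_i$ we have $A_t^\la(\vec g\,)\to g_1\cdots g_k$ everywhere. Hence $\limsup_{t\to0}|A_t^\la(\vec f\,)-f_1\cdots f_k|$ is at most
\begin{equation}\label{density}
\sum_{i=1}^kT_*^\la(g_1,\dots,g_{i-1},f_i-g_i,f_{i+1},\dots,f_k)+|f_1\cdots f_k-g_1\cdots g_k|,
\end{equation}
which tends to zero in $L^{2/k}$ as $g_i\to f_i$ in $L^2$. This proves almost everywhere convergence, and dominated convergence gives convergence in $L^{2/k}$.
\end{proof}

As an application we obtain a multilinear counterpart of the summability theorem of Carbery, Rubio de Francia and Vega \cite{CRV}.

\begin{thm}\label{Lq}
Let $2\le q<\infty$ and $\La_q=kn(\frac12-\frac1q)-1$.

{\rm(i)} If $\la>\max\{\La,\La_q\}$, then the operators $A_t^\la$, $0<t\le1$, extend from Schwartz functions to continuous maps from $(L^q)^k$ to $L^{2/k}_{\rm loc}$, and $A_t^\la(\vec f\,)\to f_1\cdots f_k$ a.e.\ as $t\to0$, for all $f_i\in L^q(\rn)$.

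{\rm(ii)} If $0\le\la<\La_q$, then $A_1^\la$ has no continuous extension to $(L^q)^k$, even with respect to local convergence in measure.
\end{thm}

This improves the theorem quoted above for $2\le q<\frac{2n}{n-1}$. The index is sharp for $q=2$ and whenever $\La_q\ge\La$. If $(k-2)(n-1)\ge4$, the last condition reads $q\ge\frac{2(n+1)}n$. We do not determine the optimal index for the remaining $q$, nor the behavior at the critical index itself.

The proof of Theorem~\ref{general} resembles the scheme devised in \cite{GHH} for bilinear multipliers of limited decay. The symbol is expanded in tensor products. As in \cite{GHH}, the part near the axes is controlled by the Hardy-Littlewood maximal function, and in the remaining part only logarithmically many dilations overlap. At a single scale the coefficients are sorted by size, and long and short columns are estimated in different ways. Here the factors of the products are Schr\"odinger waves rather than wavelets, and the columns consist of unit cubes in space-time. The point is that a set with short columns is an $n$-dimensional set in the sense of \cite{DZ}.

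The estimates of Theorem~\ref{general} are proved in Section~\ref{sec:proof}, and Theorem~\ref{Lq} in Section~\ref{sec:appl}. The negative statements in Theorems~\ref{main} and~\ref{general} are proved in Section~\ref{sec:ex}.

\section{Product decomposition}

From now on $R$ takes the values $1,2,4,\dots$, and $X\lessapprox Y$ means that $X\le C_\ep R^\ep Y$ for every $\ep>0$. We write $B_L$ for the closed ball of radius $L$ about the origin of $\rn$, and $M$ for the Hardy-Littlewood maximal operator. Fix a smooth function $0\le\phi\le1$ which equals $1$ on $B_1$ and is supported in $B_2$. Let
$$
V_\tau f=\big(e(-\tau|\xi|^2)\wh f\,\big)^\vee,\qquad
U_\tau f=\big(\phi(\xi)e(-\tau|\xi|^2)\wh f\,\big)^\vee .
$$
If $m$ is supported in $[-1,1]$, then $m(|\xi|^2)=m(|\xi|^2)\prod_i\phi(\xi_i)$. If also $m^\vee\in L^1$, Fourier inversion gives the expansion
\begin{equation}\label{prod}
T_m(\vec f\,)(x)=\int_\bbr m^\vee(\tau)\prod_{i=1}^kU_\tau f_i(x)\,d\tau .
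\end{equation}

We need two facts about the factors. The first one localizes them. Set $\omega_R(y)=(R+|y|)^{-n-1}$, so that $\|\omega_R\|_{L^1}=CR^{-1}$ and $\omega_R*|f|\le CR^{-1}Mf$.

\begin{lm}\label{kernel}
Let $\vp$ be smooth and supported in $B_2$, and let $|\tau|\le2R$. The inverse Fourier transform $K$ of $\vp(\xi)e(-\tau|\xi|^2)$ satisfies $|K(y)|\le C_\vp\,\omega_R(y)$ for $|y|\ge10R$. If $R=1$ this holds for all $y$.
\end{lm}

\begin{proof}
For $|y|\ge10R$ and $\xi\in B_2$, the gradient of $y\cdot\xi-\tau|\xi|^2$ has length at least $|y|/5$, and its second derivatives are bounded by $|y|$. We integrate by parts $n+1$ times. For the last claim we also use $|K|\le\|\vp\|_{L^1}$.
\end{proof}

The second fact is the fractal $L^2$ estimate of Du and Zhang. Our normalization differs from theirs by a translation and a fixed dilation of $x$ and $\tau$.

\begin{lm}[{\cite[Corollary 1.7]{DZ}}]\label{DZ}
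Let $1\le\alpha\le n+1$, and let $Y$ be a union of lattice unit cubes contained in a ball of radius $R$ in $\bbr^{n+1}$. Suppose that each ball of radius $\rho\ge1$ contains at most $\gamma\rho^\alpha$ of these cubes. If $\wh v$ is supported in $B_2$, then
$$
\Big(\iint_Y|V_\tau v(x)|^2dx\,d\tau\Big)^{1/2}\lessapprox\gamma^{\frac1{n+1}}R^{\frac\alpha{2(n+1)}}\|v\|_{L^2}.
$$
\end{lm}

For $(\nu,l)\in\bbz^n\times\bbz$ let $Q_{\nu,l}=(\nu,l)+[0,1]^{n+1}$. To $f\in L^2$ we attach the array
$$
u_{\nu,l}=\sup_{(x,\tau)\in Q_{\nu,l}}|U_\tau f(x)|.
$$
Its rows are obtained by fixing $l$ and its columns by fixing $\nu$.

\begin{cor}\label{array}
Every row satisfies
\begin{equation}\label{row}
\sum_\nu u_{\nu,l}^2\le C\|f\|_{L^2}^2 .
\end{equation}
If $X\subset\{(\nu,l):|l|\le R\}$ has at most $h$ points in each column, then
\begin{equation}\label{col}
\sum_{(\nu,l)\in X}u_{\nu,l}^2\lessapprox h^{\frac2{n+1}}R^{2\kappa}\|f\|_{L^2}^2 .
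\end{equation}
\end{cor}

\begin{proof}
By Sobolev's inequality,
\begin{equation}\label{sob}
u_{\nu,l}^2\le C\sum_{|\beta|\le n+1}\iint_{Q_{\nu,l}}|\partial_{x,\tau}^\beta U_\tau f(x)|^2dx\,d\tau .
\end{equation}
Each operator $\partial^\beta U_\tau$ has the same form as $U_\tau$, with $\phi$ multiplied by a polynomial. So \eqref{row} follows from Plancherel's theorem.

For \eqref{col}, tile $\rn$ by dyadic cubes $Q$ of side $R$. Let $Y_Q$ be the union of the cubes $Q_{\nu,l}$, $(\nu,l)\in X$, that lie above $Q$. A ball of radius $\rho\ge1$ meets at most $C\rho^n$ columns. Hence Lemma~\ref{DZ} applies to $Y_Q$ with $\alpha=n$, $\gamma=Ch$, and radius comparable to $R$. We apply it to the contribution of $f\one_{21Q}$, and use Lemma~\ref{kernel} for the rest of $f$. This gives
$$
\iint_{Y_Q}|\partial^\beta U_\tau f|^2\lessapprox h^{\frac2{n+1}}R^{2\kappa}\int_{21Q}|f|^2+R\int_Q(\omega_R*|f|)^2 .
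$$
Summing over $Q$ and $\beta$ yields \eqref{col}.
\end{proof}

To handle the supremum over dilations we introduce
$$
G_Rf(x)=\Big(\int_{-R}^R|U_\tau f(x)|^kd\tau\Big)^{1/k},\qquad
G_{R,j}f(x)=G_R[f(2^{-j}\cdot)](2^jx),
$$
and $G_R^*f=\sup_{j\in\bbz}G_{R,j}f$. Let $s>1$ and let $m$ be supported in $[-1,1]$. For $1\le t\le2$ the function $m(t^2\cdot)$ is supported in $[-1,1]$, and $\|m(t^2\cdot)\|_{\infty,s}\le C\|m\|_{\infty,s}$. Thus \eqref{prod}, H\"older's inequality and a dilation give
\begin{equation}\label{ptwise}
\sup_{1\le2^jt\le2}|T_{m(t^2\cdot)}(\vec f\,)|\le C\|m\|_{\infty,s}\sum_RR^{-s}\prod_{i=1}^kG_{R,j}f_i .
\end{equation}

Finally we separate the frequencies near the subspaces $\{\xi_i=0\}$. Let $\rho_0$ be the largest integer power of $2$ with $\rho_0^2R\le1$, and let $\vp(\xi)=\phi(\xi)-\phi(2\xi)$. Then
\begin{equation}\label{LP}
\phi(\xi)=\phi(\xi/\rho_0)+\sum_{\rho_0<\rho\le1}\vp(\xi/\rho),
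\end{equation}
where $\rho$ runs over powers of $2$. Following \cite{GHH}, we call the first term the off-diagonal part and the sum the diagonal part. The last claim of Lemma~\ref{kernel}, after a dilation, shows that
\begin{equation}\label{low}
\big|\big(\phi(\xi/\rho_0)e(-\tau|\xi|^2)\wh f\,\big)^\vee\big|\le CMf\qquad\text{for }|\tau|\le R .
\end{equation}

\begin{rmk}
Expansions of bilinear radial symbols into products of radial functions appear in \cite{BGSY,JLV}. For $k=2$ only the $L^2$ norm in $\tau$ occurs, and the row estimate \eqref{row} is enough. For $k\ge3$ the row estimate alone gives the index $\frac{k-2}2$. Other Schr\"odinger estimates in which the time integral is taken first can be found in \cite{LRS}.
\end{rmk}

\section{Proof of the estimates in Theorem~\ref{general}}\label{sec:proof}

The single scale estimate is the following proposition. Its proof, which sorts the entries of each column, is given in the Appendix.

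\begin{prop}\label{single}
Let $1\le r\le\infty$, and let $w\ge0$ be supported in $[-R,R]$. Then
$$
\Big\|\Big(\int_\bbr|U_\tau f|^kw(\tau)\,d\tau\Big)^{1/k}\Big\|_{L^2}^k\lessapprox R^{s_r}\|w\|_{L^r}\|f\|_{L^2}^k .
$$
\end{prop}

We set
$$
\si=\frac{s_\infty}k=\frac{\La+1}k=\max\Big\{\kappa,\ \frac14+\frac1{2k}\Big\},
$$
and note that $\frac1k\le\si<\frac12$.

\begin{cor}\label{Gstar}
We have $\|G_Rf\|_{L^2}\le\|G_R^*f\|_{L^2}\lessapprox R^\si\|f\|_{L^2}$.
\end{cor}

\begin{proof}
Proposition~\ref{single} with $w=\one_{[-R,R]}$ and $r=\infty$ gives the bound for $G_R$. By dilation it gives the same bound for every $G_{R,j}$.

The diagonal part in \eqref{LP} lies between $0$ and $\phi$, and vanishes for $|\xi|\le\rho_0$. Together with \eqref{low} this shows that
$$
G_{R,j}f\le CR^{1/k}Mf+G_{R,j}f^j,
$$
where $|\wh{f^j}|\le|\wh f\,|\one_{\{2^j\rho_0\le|\xi|\le2^{j+1}\}}$. Every $\xi$ belongs to at most $C\log(2R)$ of these annuli. Therefore
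$$
\|G_R^*f\|_{L^2}^2\lessapprox R^{2/k}\|Mf\|_{L^2}^2+R^{2\si}\sum_j\|f^j\|_{L^2}^2\lessapprox R^{2\si}\|f\|_{L^2}^2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general} for $s>s_r$]
We may assume that $\|m\|_{r,s}=\|f_i\|_{L^2}=1$. Since $s>1-\frac1r$, the function $m^\vee$ is integrable and \eqref{prod} holds. Let $w_1=|m^\vee|\one_{[-1,1]}$, and $w_R=|m^\vee|\one_{\{R/2<|\tau|\le R\}}$ for $R\ge2$. Then $\|w_R\|_{L^r}\le CR^{-s}$ and
$$
|T_m(\vec f\,)|\le\sum_R\prod_{i=1}^k\Big(\int|U_\tau f_i|^kw_R(\tau)\,d\tau\Big)^{1/k}.
$$
As $2/k<1$, H\"older's inequality in $x$ and Proposition~\ref{single} give
$$
\|T_m(\vec f\,)\|_{L^{2/k}}^{2/k}\le C_\ep\sum_R\big(R^{s_r+\ep-s}\big)^{2/k},
$$
which is finite for $\ep<s-s_r$. If $r=\infty$, then \eqref{ptwise} yields
$$
T_m^*(\vec f\,)\le C\sum_RR^{-s}\prod_{i=1}^kG_R^*f_i .
$$
Since $k\si=s_\infty$, Corollary~\ref{Gstar} leads to the same convergent series.
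\end{proof}

\section{Applications to pointwise convergence on $L^q$}\label{sec:appl}

In this section $2\le q<\infty$, and we set
$$
b=n\Big(\frac12-\frac1q\Big),\qquad a=\max\{\si,b\}.
$$
Then $ka-1=\max\{\La,\La_q\}$, and $\|g\|_{L^2(B_L)}\le CL^b\|g\|_{L^q}$ for all $L>0$. We begin with a time localization lemma of the type introduced by Lee \cite{Lee}.

\begin{lm}\label{time}
If $\wh v$ is supported in $\{\rho/2\le|\xi|\le2\rho\}$, then for all $L>0$ and $\ep>0$
$$
\Big\|\Big(\int_\bbr|V_\tau v|^kd\tau\Big)^{1/k}\Big\|_{L^2(B_L)}\le C_\ep\,\rho^{-2/k}(\rho L)^\si(1+\rho L)^\ep\|v\|_{L^2}.
$$
\end{lm}

\begin{proof}
By parabolic rescaling we may take $\rho=\frac12$, so that $V_\tau v=U_\tau v$. For every ball $B$ of radius $L$ we have the local smoothing estimate \cite{Sjolin,Vega}
\begin{equation}\label{smooth}
\int_\bbr\int_B|U_\tau v|^2dx\,d\tau\le CL\|v\|_{L^2}^2 .
\end{equation}
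To recall its proof, split $\wh v$ into $2n$ pieces, on each of which $\pm\xi_i\ge(4\sqrt n)^{-1}$ for some coordinate $\xi_i$. Then replace $\xi_i$ by the variable $|\xi|^2$, and apply Plancherel's theorem with $x_i$ fixed.

Suppose first that $L<1$. By \eqref{sob} and \eqref{smooth}, every column of the array attached to $v$ has $\ell^2$ norm at most $C\|v\|_{L^2}$. Hence $\int|U_\tau v(x)|^kd\tau\le C\|v\|_{L^2}^k$ for all $x$, and the claim follows from $L^{n/2}\le L^\si$.

If $L\ge1$, we may assume that $L$ is a power of $2$. Partition $\bbr$ into intervals $I$ of length $L$. For $\tau_0\in I$ the norm of $U_\tau v(x)$ in $L^k(I)$ is at most $G_L(U_{\tau_0}v)(x)$. Since $2/k<1$, it follows that
$$
\Big(\int_\bbr|U_\tau v(x)|^kd\tau\Big)^{2/k}\le\frac1L\int_\bbr G_L(U_{\tau_0}v)(x)^2\,d\tau_0 .
$$
By Corollary~\ref{Gstar} and Lemma~\ref{kernel},
$$
\|G_Lg\|_{L^2(B_L)}\le C_\ep L^{\si+\ep}\|g\|_{L^2(B_{11L})}+CL^{1/k}\int\omega_L(y)\|g\|_{L^2(B_L-y)}\,dy .
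$$
We put $g=U_{\tau_0}v$ and take the $L^2$ norm in $\tau_0$. Minkowski's inequality and \eqref{smooth} complete the proof.
\end{proof}

\begin{prop}\label{local}
We have $\big\|\sup_{j\ge0}G_{R,j}f\big\|_{L^2(B_1)}\lessapprox R^a\|f\|_{L^q}$.
\end{prop}

\begin{proof}
If $2^j\ge R$, Lemma~\ref{kernel} gives $G_{R,j}f\le G_R^*(f\one_{B_{11}})+CMf$ on $B_1$. So Corollary~\ref{Gstar} controls the supremum over these $j$. There remain $\log_2R$ values of $j$, which we treat one at a time. After a dilation by $L=2^j$, it suffices to show that
\begin{equation}\label{loc}
\|G_Rg\|_{L^2(B_L)}\lessapprox R^aL^b\|g\|_{L^q},\qquad1\le L\le R .
\end{equation}
Terms bounded by $CR^{1/k}Mg$ are acceptable, because $\frac1k\le a$ and $M$ is bounded on $L^q$. By \eqref{low}, the off-diagonal part in \eqref{LP} is such a term.

The diagonal part has $O(\log2R)$ terms, and we consider the one with symbol $\vp(\xi/\rho)e(-\tau|\xi|^2)$. As $\rho^2R\ge1$, we can dilate by $\rho$ and apply Lemma~\ref{kernel} with $\rho^2R$ in place of $R$. This shows that on $B_L$ we may replace $g$ by $g_0=g\one_{B_{L+10\rho R}}$, with an error $CR^{1/k}Mg$.

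If $\rho R\le L$, then $\|g_0\|_{L^2}\le CL^b\|g\|_{L^q}$. Since $0\le\vp(\cdot/\rho)\le\phi$, the required bound follows from Corollary~\ref{Gstar}. If $\rho R>L$, then
$$
\|g_0\|_{L^2}\le C(\rho R)^b\|g\|_{L^q}\le C(\rho R/L)^aL^b\|g\|_{L^q}.
$$
We apply Lemma~\ref{time} and observe that
$$
\rho^{-2/k}(\rho L)^\si(\rho R/L)^a=R^a\rho^{\si+a-2/k}L^{\si-a}\le R^a,
$$
because $a\ge\si\ge\frac1k$. This proves \eqref{loc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lq}]
(i) The operators $U_\tau$ are convolutions with Schwartz functions, so they act on $L^q$. For $0<t\le1$ we choose $j\ge0$ with $1\le2^jt<2$, and define $A_t^\la(\vec f\,)$ by the corresponding dilate of \eqref{prod}. As in \eqref{ptwise}, these integrals are dominated absolutely by
$$
C\sum_RR^{-1-\la}\prod_{i=1}^k\sup_{j\ge0}G_{R,j}f_i .
$$
Since $1+\la>ka$, Proposition~\ref{local} shows that the $L^{2/k}$ quasi-norm of this function on any unit ball is at most $C\prod_i\|f_i\|_{L^q}$. Hence, outside a null set, the integrals converge for all $t\le1$, and they define the continuous extensions. Almost everywhere convergence follows from \eqref{density}, with the supremum restricted to $t\le1$.

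(ii) Let $\wh f(\xi)=\chi(|\xi|^2)e(R|\xi|^2)$, where $0\le\chi\in C_c^\infty(0,\infty)$ and $\chi(1/k)>0$. We have $\|f\|_{L^2}=C$, and the dispersive estimate gives $\|f\|_{L^\infty}\le CR^{-n/2}$. Thus $\|f\|_{L^q}\le CR^{-b}$. In polar coordinates,
$$
A_1^\la(f,\dots,f)(x)=\int_0^1(1-\mu)^\la e(R\mu)H(x,\mu)\,d\mu,
$$
where
$$
H(x,\mu)=\tfrac12\mu^{\frac{kn}2-1}\int_{\mathbb S^{kn-1}}\prod_{i=1}^k\chi(\mu|\theta_i|^2)\,e(\sqrt\mu\,x\cdot\theta_i)\,d\theta .
$$
This function is smooth and compactly supported in $\mu$, and $H(0,1)>0$. By \eqref{erd}, for large $R$ we have $|A_1^\la(f,\dots,f)|\ge cR^{-1-\la}$ on a fixed ball about the origin. If $1+\la<kb$, choose $b'$ with $\frac{1+\la}k<b'<b$. Then $R^{b'}f\to0$ in $L^q$, while $|A_1^\la(R^{b'}f,\dots,R^{b'}f)|\to\infty$ uniformly on that ball.
\end{proof}

\section{Counterexamples}\label{sec:ex}

We fix a small number $\eta=\eta(n,k)>0$ and a smooth function $\Psi\ge0$ on $\rn$, supported in $B_\eta$, with $\Psi(0)>0$ and $\int\Psi=1$. Let $D$ be a large power of $2$, and put
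$$
L=D^{n+1},\qquad R=L^2,\qquad\text{so that}\quad D^n=R^\kappa .
$$
Points of $\rn$ are written as $x=(x_1,x')$, where $x'$ is absent if $n=1$. The first example is a traveling wave packet, as in Dahlberg and Kenig \cite{DK}.

\begin{lm}\label{plate}
Let $\la\ge0$. There is a Schwartz function $g$ with $\|g\|_{L^2}\le CR^{n/2}$ such that
$$
|A^\la_{1/\sqrt k}(g,\dots,g)(x)|\ge cR^{\frac{k-2}4-\la}\qquad\text{for }x\in[R/2,R]^n .
$$
\end{lm}

\begin{proof}
Let $\wh g(\xi)=L^{3/2}R^{n-1}\Psi(L(\xi_1-1),R\xi')$, so that $\|g\|_{L^2}^2=CR^n$. In the integral defining $A^\la_{1/\sqrt k}$ we write the $i$-th frequency as $(1+\zeta_{i,1}/L,\ \zeta_i'/R)$. The symbol becomes $(kL)^{-\la}\mu_+^\la$, where
$$
\mu=-2\sum_i\zeta_{i,1}-L^{-1}P(\zeta),\qquad P(\zeta)=\sum_i\big(\zeta_{i,1}^2+L^{-2}|\zeta_i'|^2\big).
$$
The phase becomes
$$
kx_1-\frac{x_1\mu}{2L}+\Theta,\qquad\Theta=\frac1R\Big(x'\cdot\sum_i\zeta_i'-\frac{x_1}2P(\zeta)\Big).
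$$
For $x\in[R/2,R]^n$ and $\zeta_i\in B_\eta$, the $\zeta$-derivatives of $\Theta$ are bounded, and $|\Theta|\le\frac18$ if $\eta$ is small. We replace $\zeta_{1,1}$ by the variable $\mu$ and integrate in the other variables. This gives
$$
|A^\la_{1/\sqrt k}(g,\dots,g)(x)|=L^{k/2}(kL)^{-\la}\Big|\int_0^\infty\mu^\la H(\mu)\,e\Big(-\frac{x_1\mu}{2L}\Big)d\mu\Big| .
$$
The change of variables tends smoothly to an invertible linear one as $L\to\infty$. So the functions $H$, which depend on $x$ and $L$, lie in a bounded subset of $C_c^\infty(\bbr)$. Moreover $\operatorname{Re}H(0)\ge c$, since $\Psi\ge0$, $\Psi(0)>0$ and $|\Theta|\le\frac18$. As $x_1/L$ is comparable to $L$, formula \eqref{erd} gives the lower bound $cL^{k/2-1-2\la}=cR^{\frac{k-2}4-\la}$.
\end{proof}

The second example is a version of Bourgain's \cite{Bourgain}. We use the approach of Luc\`a and Rogers \cite{LR}, in which a periodic solution drifts across its period cell. We include the proof because we need to know the set of times.

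\begin{lm}\label{talbot}
Let $n\ge2$ and $\mathcal T=D^2\bbz\cap[0,R)$, so that $\#\mathcal T=R^{2\kappa}$. There are a Schwartz function $f$, with $\wh f$ supported in $B_1$ and $\|f\|_{L^2}\le CR^{n/2}$, and a set $Z\subset[0,R]^n$ with $|Z|\ge cR^n$, such that
\begin{equation}\label{large}
\max_{\tau\in\mathcal T}|U_\tau f(x)|\ge cR^\kappa\qquad\text{for }x\in Z .
\end{equation}
Moreover, $|U_\tau f(x)|\le C|\tau|^{-1}$ for $x\in[0,R]^n$ and $|\tau|\ge4R$.
\end{lm}

\begin{proof}
Let $\theta=(2D^2)^{-1}(1,D^{-1},\dots,D^{2-n})\in\bbr^{n-1}$ and
$$
\wh f(\xi)=DLR^{n-1}\sum_{z\in\bbz^{n-1},\,|z|\le D/2}\Psi\Big(L\big(\xi_1-\tfrac12\big),\ R\big(\xi'-\theta-\tfrac zD\big)\Big).
$$
The summands have disjoint supports contained in $B_1$, so
$$
\|f\|_{L^2}^2\le CD^{n+1}LR^{n-1}=CR^n .
$$
Changing variables and removing a unimodular factor, we find that
$$
|U_\tau f(x)|=D\Big|\sum_z\int\Psi(\zeta)e(\Phi)\,d\zeta\Big|,
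$$
where
\begin{align*}
\Phi={}&\frac{(x_1-\tau)\zeta_1}L-\frac{\tau\zeta_1^2}R+\frac{(x'-2\tau\theta)\cdot z}D-\frac{\tau|z|^2}{D^2}\\
&+\Big(x'-2\tau\theta-\frac{2\tau z}D-\frac{\tau\zeta'}R\Big)\cdot\frac{\zeta'}R .
\end{align*}
Let $Z$ be the set of $x\in[0,R)^n$ for which some $\tau\in\mathcal T$ satisfies
$$
|x_1-\tau|\le L\qquad\text{and}\qquad\operatorname{dist}(x'-2\tau\theta,\ D\bbz^{n-1})\le\eta .
$$
For such $x$ and $\tau$, every term of $\Phi$ is within $C_n\eta$ of an integer. If $\eta$ is small, then $\operatorname{Re}e(\Phi)\ge\frac12$, and so $|U_\tau f(x)|\ge cD^n=cR^\kappa$.

To estimate $|Z|$, fix $x_1\in[0,R)$. The dyadic interval of length $L$ containing $x_1$ contains the times $\tau=D^2j$ for $D^{n-1}$ consecutive integers $j$. We claim that the corresponding points
$$
2\tau\theta=j(1,D^{-1},\dots,D^{2-n})
$$
are $1$-separated modulo $D\bbz^{n-1}$. Indeed, let $0<|j-j'|<D^{n-1}$, and let $D^i$ be the largest power of $D$ dividing $j-j'$. Then $0\le i\le n-2$, and the coordinate $(j-j')D^{-i}$ is an integer not divisible by $D$. Hence the balls of radius $\eta$ about these $D^{n-1}$ points are disjoint in the torus $\bbr^{n-1}/D\bbz^{n-1}$, and they fill a fixed proportion of it. Since $D$ divides $R$, we obtain $|Z|\ge cR^n$.

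Finally, if $x\in[0,R]^n$ and $|\tau|\ge4R$, then $|\partial_{\zeta_1}\Phi|\ge|\tau|/(2L)\ge|\tau|^{1/2}$ and $|\partial_{\zeta_1}^2\Phi|\le|\tau|/L$. Three integrations by parts in $\zeta_1$ give
$$
|U_\tau f(x)|\le CR^\kappa|\tau|^{-3/2}\le C|\tau|^{-1}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (ii)]
Let $\delta=\La-\la>0$. By dilation, the norm of $A_t^\la$ from $L^2\times\cdots\times L^2$ to $L^{2/k}$ does not depend on $t$. We first show that this norm is infinite, and that for arbitrarily large $R$ there is a function $g$ with
\begin{equation}\label{bad}
\|g\|_{L^2}\le CR^{n/2},\qquad\big|\{x\in[0,R]^n:\ T_*^\la(g,\dots,g)(x)\ge cR^\delta\}\big|\ge c_0R^n .
\end{equation}
If $\La=\frac{k-2}4$, both claims follow from Lemma~\ref{plate}.

Otherwise $n\ge2$, $\si=\kappa$ and $\delta=k\kappa-1-\la$. Take $f$ and $Z$ from Lemma~\ref{talbot}. Let $\wh g(\xi)=e^{|\xi|^2}\wh f(\xi)$, so that $\|g\|_{L^2}\le CR^{n/2}$, and set
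$$
F(x,\mu)=e^{-\mu}\mu^\la A^\la_{1/\sqrt\mu}(g,\dots,g)(x),\qquad\mu>0 .
$$
For $y\ge0$ and $\operatorname{Re}z>0$ we have $\int_0^\infty(\mu-y)_+^\la e^{-z\mu}d\mu=\Gamma(\la+1)z^{-\la-1}e^{-zy}$. With $z=1+2\pi i\tau$ this yields
\begin{equation}\label{laplace}
\int_0^\infty F(x,\mu)e(-\tau\mu)\,d\mu=\frac{\Gamma(\la+1)}{(1+2\pi i\tau)^{\la+1}}\,\big(U_\tau f(x)\big)^k .
\end{equation}
From \eqref{large} we deduce that
\begin{equation}\label{L1}
\int_0^\infty|F(x,\mu)|\,d\mu\ge cR^\delta\qquad\text{for }x\in Z .
\end{equation}
The left side is at most $\Gamma(\la+1)T_*^\la(g,\dots,g)(x)$, so \eqref{bad} holds.

To pass to a single operator, we use the upper bounds already proved to show that $F(x,\cdot)$ cannot concentrate on a small set. By \eqref{laplace}, Fourier inversion and the last claim of Lemma~\ref{talbot}, for $x\in[0,R]^n$ we have
$$
\|F(x,\cdot)\|_{L^\infty}\le CW(x),\qquad W=1+\sum_{R'\le4R}(R')^{-1-\la}(G_{R'}f)^k,
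$$
where $R'=1,2,4,\dots$. Corollary~\ref{Gstar} gives $\int_{[0,R]^n}W^{2/k}\lessapprox R^{n+2\delta/k}$. Fix $0<\ep<2\delta/k$. By Chebyshev's inequality, for large $R$ we have $W\le R^{\delta+\ep}$ on at least half of $Z$. At these points \eqref{L1} implies
$$
\int_0^\infty|F(x,\mu)|^{2/k}d\mu\ge cR^\delta R^{-(\delta+\ep)(1-\frac2k)}\ge cR^{\frac{2\delta}k-\ep}.
$$
Thus $R^{-n}\iint|F|^{2/k}\,dx\,d\mu\to\infty$ as $R\to\infty$. If $A_1^\la$ were bounded, however, we would have
$$
\iint|F|^{2/k}dx\,d\mu\le C\|g\|_{L^2}^2\int_0^\infty(e^{-\mu}\mu^\la)^{2/k}d\mu\le CR^n .
$$
So $A_1^\la$ is unbounded.

Divergence follows from \eqref{bad} by the category argument behind Banach's principle. For a dyadic cube $Q$ and a positive integer $N$, let $\mathcal F_{Q,N}$ be the set of $\vec f\in(L^2)^k$ with
$$
\big|\{x\in Q:\ T_*^\la(\vec f\,)(x)>N\}\big|\le2^{-k-1}c_0|Q| .
$$
Since $A_t^\la(\vec f\,)(x)$ is continuous in $\vec f$, Fatou's lemma shows that $\mathcal F_{Q,N}$ is closed. Suppose that it has an interior point $\vec f$. By multilinearity,
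$$
A_t^\la(v,\dots,v)=\sum_{\iota\in\{0,1\}^k}(-1)^{k-|\iota|}A_t^\la(f_1+\iota_1v,\dots,f_k+\iota_kv).
$$
Hence for all $v$ of sufficiently small $L^2$ norm, the inequality $T_*^\la(v,\dots,v)>2^kN$ holds on a subset of $Q$ of measure at most $c_0|Q|/2$. Let $v$ be the function $R^{-\delta/(2k)}g$ composed with the dilation and translation that map $Q$ onto $[0,R)^n$. Then $\|v\|_{L^2}\to0$ as $R\to\infty$, and we contradict \eqref{bad}.

By Baire's theorem, some $\vec f$ lies in none of the sets $\mathcal F_{Q,N}$. The set where $T_*^\la(\vec f\,)=\infty$ then occupies at least the proportion $2^{-k-1}c_0$ of every dyadic cube. By the Lebesgue density theorem its complement is null. Since $|A_t^\la(\vec f\,)|\le Ct^{-kn/2}\prod_i\|f_i\|_{L^2}$, we conclude that $\limsup_{t\to0}|A_t^\la(\vec f\,)|=\infty$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general} for $s<s_r$]
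We may assume that $s>0$. If $s<\frac{k+2}4-\frac1r$, choose $0<\la<\frac{k-2}4$ with $s<\la+1-\frac1r$. The function $m(\mu)=\chi(\mu)(1-\mu)_+^\la$ from the Introduction has $\|m\|_{r,s}<\infty$, while $T_m=A_1^\la$ is unbounded. This covers all $s<s_r$ when $n=1$.

It remains to consider $n\ge2$ and $s<(k-\frac2r)\kappa$. Take $f$, $Z$ and $\mathcal T$ from Lemma~\ref{talbot}. Let $\chi_0\in C_c^\infty(-2k,2k)$ equal $1$ on $[0,k]$, and for signs $\varepsilon_\tau=\pm1$ let
$$
m(\mu)=\chi_0(\mu)\sum_{\tau\in\mathcal T}\varepsilon_\tau e(-\tau\mu).
$$
Then $m^\vee$ is a signed sum of $R^{2\kappa}$ separated translates of a Schwartz function, centered in $[0,R]$. So $\|m\|_{r,s}\le CR^{s+2\kappa/r}$. Moreover
$$
T_m(f,\dots,f)=\sum_{\tau\in\mathcal T}\varepsilon_\tau(U_\tau f)^k .
$$
By Khintchine's inequality and \eqref{large}, some choice of signs gives
$$
\int|T_m(f,\dots,f)|^{2/k}dx\ge c\int_Z\max_{\tau\in\mathcal T}|U_\tau f|^2dx\ge cR^{n+2\kappa}.
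$$
The norm of $T_m$ is therefore at least $cR^{k\kappa}$. Replacing $m$ by $m(2k\,\cdot)$ puts its support in $[-1,1]$, preserves the operator norm, and changes $\|m\|_{r,s}$ by a bounded factor. Since $k\kappa>s+2\kappa/r$, estimate \eqref{gen} fails as $R\to\infty$.
\end{proof}

\section{Appendix: Proof of Proposition~\ref{single}}

The argument resembles that in the appendix of \cite{GHH}, with the two estimates of Corollary~\ref{array} in place of the disjointness of the supports of wavelets.

\begin{proof}[Proof of Proposition~\ref{single}]
We normalize $\|f\|_{L^2}=\|w\|_{L^r}=1$. The coefficients $a_l=\int_l^{l+1}w$ vanish unless $-R\le l<R$, and their $\ell^r$ norm is at most $1$. It is enough to prove that
\begin{equation}\label{goal}
\sum_\nu\Big(\sum_la_lu_{\nu,l}^k\Big)^{2/k}\lessapprox R^{2s_r/k}.
\end{equation}
We will show that every set $E$ of $N\ge1$ integers in $[-R,R)$ satisfies
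\begin{equation}\label{level}
\sum_\nu\Big(\sum_{l\in E}u_{\nu,l}^k\Big)^{2/k}\lessapprox\big(N^{1/r}R^{s_r}\big)^{2/k}.
\end{equation}
Granting this, we apply it to the nonempty sets $E_d=\{l:2^{-d-1}<a_l\le2^{-d}\}$, $d\ge0$. We have $(\#E_d)^{1/r}\le\min\{2^{d+1},2R\}$ and
$$
\sum_{d\ge0}\big(2^{-d}\min\{2^{d+1},2R\}\big)^{2/k}\le C\log(2R).
$$
Since $2/k<1$, this gives \eqref{goal}.

To prove \eqref{level}, arrange the entries $u_{\nu,l}$, $l\in E$, of each column in decreasing order as $u_{\nu,1}^*\ge\dots\ge u_{\nu,N}^*$. Let $h$ run over the powers of $2$ in $[1,N]$. Let $X_h\subset\bbz^n\times E$ consist of the positions of the first $h$ entries of every column, and set
$$
S_h=\sum_{(\nu,l)\in X_h}u_{\nu,l}^2\ \ge\ h\sum_\nu(u^*_{\nu,h})^2 .
$$
Grouping the entries of rank $h,\dots,2h-1$, we see that the left side of \eqref{level} is at most
$$
\sum_h\sum_\nu h^{2/k}(u_{\nu,h}^*)^2\le\sum_h\big(h^{1-\frac k2}S_h^{\frac k2}\big)^{2/k}.
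$$
The set $X_h$ meets at most $N$ rows, so \eqref{row} gives $S_h\le CN$, and in particular $S_h^{1/r}\le CN^{1/r}$. As $h$ takes $O(\log2R)$ values, it remains to check that
\begin{equation}\label{last}
h^{1-\frac k2}S_h^{\frac k2-\frac1r}\lessapprox R^{s_r}.
\end{equation}
Note that $\frac k2-\frac1r>0$.

For long columns, that is, for $h\ge R^{1/2}$, we use $S_h\le CN\le CR$. The left side of \eqref{last} is then at most
$$
CR^{\frac12-\frac k4}R^{\frac k2-\frac1r}=CR^{\frac{k+2}4-\frac1r}.
$$
For short columns, that is, for $1\le h\le R^{1/2}$, we use \eqref{col}. Up to a factor $C_\ep R^\ep$, the left side of \eqref{last} is at most
$$
h^{1-\frac k2}\big(h^{\frac2{n+1}}R^{\frac n{n+1}}\big)^{\frac k2-\frac1r}.
$$
This expression is monotone in $h$. Its value at $h=1$ is $R^{(k-\frac2r)\kappa}$, and its value at $h=R^{1/2}$ is $R^{\frac{k+2}4-\frac1r}$. Both are at most $R^{s_r}$, which proves \eqref{last}.
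\end{proof}

\begin{thebibliography}{99}

\bibitem{BGSY} F. Bernicot, L. Grafakos, L. Song, and L. Yan, \emph{The bilinear Bochner-Riesz problem}, J. Anal. Math. 127 (2015), 179--217.

\bibitem{Bourgain} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016), 393--396.

\bibitem{CRV} A. Carbery, J. L. Rubio de Francia, and L. Vega, \emph{Almost everywhere summability of Fourier integrals}, J. London Math. Soc. (2) 38 (1988), 513--524.

\bibitem{CM} R. R. Coifman and Y. Meyer, \emph{On commutators of singular integrals and bilinear singular integrals}, Trans. Amer. Math. Soc. 212 (1975), 315--331.

\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, \emph{A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908, Springer, 1982, 205--209.

\bibitem{DG} G. Diestel and L. Grafakos, \emph{Unboundedness of the ball bilinear multiplier operator}, Nagoya Math. J. 185 (2007), 151--159.

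\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. (2) 189 (2019), 837--861.

\bibitem{Erdelyi} A. Erd\'elyi, \emph{Asymptotic Expansions}, Dover, New York, 1956.

\bibitem{GHH} L. Grafakos, D. He, and P. Honz\'ik, \emph{Maximal operators associated with bilinear multipliers of limited decay}, J. Anal. Math. 143 (2021), 231--251.

\bibitem{GHHP} L. Grafakos, D. He, P. Honz\'ik, and B. J. Park, \emph{Initial $L^2\times\cdots\times L^2$ bounds for multilinear operators}, Trans. Amer. Math. Soc. 376 (2023), 3445--3472.

\bibitem{GL} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. 128 (2006), 91--119.

\bibitem{HLZ} D. He, K. Li, and J. Zheng, \emph{On pointwise convergence of multilinear Bochner-Riesz means}, arXiv:2412.00296.

\bibitem{HM} P. Honz\'ik and M. Male\v{c}ek, \emph{Boundedness of bilinear radial Fourier multipliers}, arXiv:2601.09412.

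\bibitem{JL} E. Jeong and S. Lee, \emph{Maximal estimates for the bilinear spherical averages and the bilinear Bochner-Riesz operators}, J. Funct. Anal. 279 (2020), 108629.

\bibitem{JLV} E. Jeong, S. Lee, and A. Vargas, \emph{Improved bound for the bilinear Bochner-Riesz operator}, Math. Ann. 372 (2018), 581--609.

\bibitem{JS} K. Jotsaroop and S. Shrivastava, \emph{Maximal estimates for bilinear Bochner-Riesz means}, Adv. Math. 395 (2022), 108100.

\bibitem{Lee} S. Lee, \emph{On pointwise convergence of the solutions to Schr\"odinger equations in $\bbr^2$}, Int. Math. Res. Not. (2006), Art. ID 32597.

\bibitem{LRS} S. Lee, K. M. Rogers, and A. Seeger, \emph{On space-time estimates for the Schr\"odinger operator}, J. Math. Pures Appl. 99 (2013), 62--85.

\bibitem{LR} R. Luc\`a and K. M. Rogers, \emph{A note on pointwise convergence for the Schr\"odinger equation}, Math. Proc. Cambridge Philos. Soc. 166 (2019), 209--218.

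\bibitem{Shuin} K. Shuin, \emph{$L^p$ estimates for multilinear maximal Bochner-Riesz means and square function}, arXiv:2408.17069.

\bibitem{Sjolin} P. Sj\"olin, \emph{Regularity of solutions to the Schr\"odinger equation}, Duke Math. J. 55 (1987), 699--715.

\bibitem{Vega} L. Vega, \emph{Schr\"odinger equations: pointwise convergence to the initial data}, Proc. Amer. Math. Soc. 102 (1988), 874--878.

\end{thebibliography}

\end{document}
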